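# Kusuoka–Stroock bounds and cubature on Wiener space without the UFG condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kusuoka–Stroock derivative bounds, and the resulting high-order convergence of cubature on Wiener space for Lipschitz payoffs, have been known under Hörmander's condition or Kusuoka's weaker finite generation (UFG) condition. We prove both for arbitrary $C_b^\infty$ vector fields and for payoffs of any positive Hölder exponent, with no loss of rate. Gaussian schemes keep their full order on uniform meshes. In particular, the Wong–Zakai and Ninomiya–Victoir schemes have orders one and two in the Wasserstein-1 distance for every equation with $C_b^\infty$ coefficients. A counterexample shows that Hölder continuity cannot be replaced by a weaker modulus of continuity.

## 1. The problem and the results

### 1.1 Setting

Let $V_0,\dots,V_d$ be vector fields on $\mathbb R^D$ of class $C_b^\infty$, that is, bounded with all their derivatives. Let $(B^1,\dots,B^d)$ be a Brownian motion, put $B^0_t=t$, and define
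$$
d\xi_t=\sum_{i=0}^dV_i(\xi_t)\circ dB^i_t,\qquad P_tf(x)=\mathbb E_xf(\xi_t).
$$
The time horizon is $1$; other horizons follow by rescaling. We write $\|f\|$ for the supremum norm, and
$$
|f|_k=\sum_{j=1}^k\|\nabla^jf\|,\qquad [f]_\theta=\sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^\theta}.
$$

For a word $\alpha$ in the letters $0,\dots,d$, let $\|\alpha\|$ be its length plus its number of zeros. A *bracket* is a vector field
$$
\operatorname{ad}_\alpha V_i=[V_{\alpha_1},[V_{\alpha_2},\dots,[V_{\alpha_r},V_i]\dots]],\qquad 1\le i\le d,
$$
where $\alpha$ may be empty. Its *weight* is $\|\alpha\|+1$. By the Jacobi identity, every iterated commutator other than $V_0$ itself is a linear combination of brackets of the same weight.

A *monomial* is a product $\mathcal U=U_1\cdots U_k$ of brackets, viewed as a differential operator. Its *order* is $k$, and its weight is the sum of the weights of its factors.

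The **UFG condition** says that every bracket is a $C_b^\infty$-linear combination of a fixed finite set of brackets.

A *scheme of degree $m\ge2$* is a random Lipschitz path $\omega=(\omega^0,\bar\omega):[0,1]\to\mathbb R\times\mathbb R^d$ with the following properties:

- $\omega(0)=0$ and $\omega^0(1)=1$;
- $\mathbb Ee^{c\operatorname{Lip}\omega}<\infty$ for every $c$;
- $\mathbb ES_1^\alpha(\omega)=\mathbb ES_1^\alpha(B)$ whenever $\|\alpha\|\le m$.

Here $S^\alpha_s(\omega)=\int_{0<s_1<\dots<s_r<s}d\omega^{\alpha_1}_{s_1}\cdots d\omega^{\alpha_r}_{s_r}$, with Stratonovich integrals for $B$. One step of size $h$ is
$$
Q_hf(x)=\mathbb Ef(y_1),\qquad \dot y_s=\sum_{i=0}^dh^{\|i\|/2}V_i(y_s)\,\dot\omega^i_s,\quad y_0=x. \tag{1}
$$
Finitely supported schemes are the cubature formulas of Lyons and Victoir, which exist for every $m$ [LV]. The stochastic Taylor formula [LV] gives, for some $m'$ depending on $m$,
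$$
\|Q_hg-P_hg\|\le Ch^{(m+1)/2}|g|_{m'},\qquad g\in C_b^\infty,\ h\le1. \tag{2}
$$

We call a scheme *Gaussian* if $\bar\omega(s)=\phi(s)Z+b(s)$, where:

- $Z\sim N(0,I_d)$ is independent of $(\omega^0,\phi,b)$;
- $\phi$ is a matrix-valued path with $\phi(0)=0$ and $\phi(1)=I_d$;
- $\operatorname{Lip}\omega^0$ and $\operatorname{Lip}\phi$ have deterministic bounds.

Examples are the Wong–Zakai scheme $\omega(s)=(s,sZ)$, of degree 3, and the Ninomiya–Victoir [NV] and Ninomiya–Ninomiya [NN] schemes, of degree 5. The Ninomiya–Victoir path moves by $1/2$ along axis $0$. It then moves by $Z^i$ along each axis $i\ge1$, in increasing or decreasing order according to a fair coin, and finally by $1/2$ along axis $0$.

### 1.2 Previous results

**Derivative bounds.** For monomials of total weight $w$, the bound
$$
\|\mathcal UP_t\,\mathcal U'f\|\le Ct^{-w/2}\|f\|
$$
was proved by Kusuoka and Stroock [KS] under a uniform Hörmander condition, and by Kusuoka [K1] under UFG; see also [CLL]. Its Lipschitz version is $\|\mathcal UP_tf\|\le Ct^{(1-w)/2}[f]_1$. Nee [Ne] and Crisan, Manolarakis and Nee [CMN] treat finite smoothness and a local form of finite generation.

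**Cubature.** Under UFG, schemes of degree $m$ have order $(m-1)/2$ for Lipschitz payoffs on graded meshes. This is due to Kusuoka [K2] and Lyons and Victoir [LV], with later developments in [CG, CMN, DTV]. Some versions impose a further condition on $V_0$.

**Uniform meshes.** Rates for bounded measurable payoffs are known under ellipticity [BR], under Hörmander conditions [BT, R], and, for Gaussian schemes such as Ninomiya–Victoir, under UFG [K3].

**No bracket condition.** Here the best general Wasserstein rate I know for the Wong–Zakai and Ninomiya–Victoir schemes is their strong rate $1/2$; see [AJC] for the latter. Flint and Lyons [FL] obtain the pathwise Wasserstein rate $1-\varepsilon$ for a different scheme, which uses Gaussian substitutes for Lévy areas.

UFG can fail simply because a noise coefficient is smoothly switched off in some region. To my knowledge it has remained open whether the theory for Lipschitz payoffs needs any such hypothesis. We show that it does not.

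### 1.3 New results

In Theorems 1–3, the fields $V_0,\dots,V_d\in C_b^\infty$ and the exponent $\theta\in(0,1]$ are **arbitrary**. The constants depend on the fields only through $D$, $d$ and an upper bound for one $C_b^r$ norm. In particular, they stay bounded when an elliptic equation degenerates.

**Theorem 1 (derivative bounds).** Let $\mathcal U,\mathcal U'$ be monomials, one of which may be empty, of total weight $w\ge1$. Then
$$
\|\mathcal UP_t\,\mathcal U'f\|\le C\,t^{(\theta-w)/2}[f]_\theta,\qquad f\in C_b^\infty,\ 0<t\le1.
$$
If $f$ is only bounded and $\theta$-Hölder, the distribution $\mathcal UP_tf$ is a continuous function and satisfies the corresponding bound.

The power of $t$ is already optimal for the heat semigroup.

**Theorem 2 (cubature).** Take any scheme of degree $m$ and any partition $0=t_0<\dots<t_n=1$, with steps $h_l=t_l-t_{l-1}$. For every $\theta$-Hölder $f$,
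$$
\|P_1f-Q_{h_1}\cdots Q_{h_n}f\|\le C[f]_\theta\Big(h_n^{\theta/2}+\sum_{l<n}\frac{h_l^{(m+1)/2}}{(1-t_l)^{(m+1-\theta)/2}}\Big).
$$
For $t_l=1-(1-l/n)^\mu$ with $\mu>(m-1)/\theta$, the right side is at most $C_\mu[f]_\theta\, n^{-(m-1)/2}$.

**Theorem 3 (uniform meshes).** For every Gaussian scheme of degree $m$ and every $\theta$-Hölder $f$,
$$
\|P_1f-Q_{1/n}^nf\|\le C[f]_\theta\,n^{-(m-1)/2},\qquad n\ge1.
$$

Taking $\theta=1$ gives Wasserstein-1 order one for Wong–Zakai, and order two for Ninomiya–Victoir and Ninomiya–Ninomiya.

The use of flows in (1) matters. For Brownian motion on the unit circle in $\mathbb R^2$, the Euler scheme ends at distance of order $n^{-1/2}$ from the circle, so its Wasserstein order is only $1/2$.

Under UFG one can take bounded measurable $f$. Without it, the Hölder scale is the exact threshold. For a concave modulus of continuity $\varpi$, put
$$
\|f\|_\varpi=\|f\|+\sup_{x\neq y}\frac{|f(x)-f(y)|}{\varpi(|x-y|)}.
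$$

**Theorem 4 (sharpness).** Suppose $\limsup_{s\downarrow0}s^{-\theta}\varpi(s)=\infty$ for every $\theta>0$. Then there are $C_b^\infty$ vector fields on $\mathbb R^2$ for which:

1. no bound $\|V_1^2P_1f\|\le C\|f\|_\varpi$ holds on $C_b^\infty$;
2. no bound $\|P_1f-Q_{1/n}^nf\|\le Cn^{-p}\|f\|_\varpi$ with $p>1/2$ holds for the Wong–Zakai or the Ninomiya–Victoir scheme.

### 1.4 Method

A related argument is that of Kosenkova, Kulik and Pavlyukevich [KKP], who prove weak order one for Wong–Zakai approximations of Marcus equations with $f\in C_b^4$. They view $f$, composed with the time-one map of the ODE, as a function of the noise increments. Its derivatives in those increments reproduce derivatives of $f$ along the vector fields. This matches the generators of the scheme and the equation, and telescoping gives the rate.

We also telescope, and we use a similar relation in reverse. Over many steps, a derivative along any bracket can be recovered from derivatives in the noise increments, up to an error that is an arbitrarily high power of the elapsed time. Noise derivatives can be integrated by parts.

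UFG is normally used to make such an inversion exact. We keep the error instead. For the part of $f$ at frequency $\lambda$, we integrate by parts only during a time $\lambda^{-\varepsilon}$. The error is then negligible, and any positive Hölder exponent absorbs the cost of the short time.

Three ideas are borrowed. Gram matrices of iterated integrals are used in [KS, K1]. Balancing short-time approximation against smoothing follows Fournier–Printems [FP] and Bally–Caramellino [BC]. Splitting the telescoping sum at its midpoint follows Bally–Talay [BT].

## 2. Stability

Take independent copies $\omega_1,\dots,\omega_n$ of a scheme. Define a path $W$ on $[0,1]$ by $W_0=0$ and
$$
W^i_{(l-1+u)/n}=W^i_{(l-1)/n}+n^{-\|i\|/2}\omega_l^i(u),\qquad 0\le u\le1.
$$
For $\rho\in[0,1]$, let $X_s=X_s(x,\rho)$ solve the ODE
$$
dX_s=\sum_{i=0}^d\rho^{\|i\|}V_i(X_s)\,dW_s^i,\qquad X_0=x.
$$
Then $Q_{t/n}^ng(x)=\mathbb Eg(X_1)$ for $t=\rho^2$. Write $S_s^\alpha=S_s^\alpha(W)$.

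**Lemma 5.** Each of the following is bounded in every $L^q$, $q<\infty$, uniformly in $n,s,x,\rho$: the integral $S_s^\alpha$, the matrix $(\partial_xX_s)^{-1}$, and any fixed derivative of positive order of $X_s$ in $(x,\rho)$.

*Proof.* Each quantity consists of components of a solution of a linear system
$$
dY=\sum_iM_i(X,\rho)\,Y\,dW^i,
$$
with $Y_0$ constant and $M_i$ bounded with bounded derivatives. This is immediate for iterated integrals and for the inverse Jacobian. For derivatives of order at most $r$, let $Y$ list all products of positive-order derivatives of components of $X$ whose orders sum to at most $r$, including the empty product. The chain rule gives a closed linear system for this list.

Put $y=Y_{(l-1)/n}$ and $\Lambda=\operatorname{Lip}\omega_l$. Gronwall's inequality gives $|Y_s|\le e^{C\Lambda}|y|$ during step $l$. Freezing the integrand at the start of the step gives
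$$
Y_{l/n}=y+n^{-1/2}\sum_{i\ge1}M_i(X_{(l-1)/n},\rho)\,y\,\omega_l^i(1)+O\big(n^{-1}e^{C\Lambda}|y|\big).
$$
The middle term has conditional mean zero. For $q\ge2$,
$$
|y+z|^q\le|y|^q+q|y|^{q-2}y\cdot z+C\big(|y|^{q-2}|z|^2+|z|^q\big).
$$
Hence $\mathbb E|Y_{l/n}|^q\le(1+C/n)\,\mathbb E|y|^q$. Iterate. ∎

By the lemma and the chain rule, $\Pi=Q_h^j$ with $jh\le1$ satisfies
$$
|\Pi g|_k\le C|g|_k,\qquad[\Pi f]_\theta\le C[f]_\theta. \tag{3}
$$
The same bounds for $\Pi=P_t$, $t\le1$, are classical. Boundedness of the coefficients also gives
$$
\|Q_hf-f\|+\|P_hf-f\|\le Ch^{\theta/2}[f]_\theta. \tag{4}
$$

## 3. Approximate integration by parts

**Proposition 6.** Fix a Gaussian scheme, a monomial $\mathcal U$ of order $k\ge1$ and weight $w$, and an integer $N\ge1$. There are $n_0$ and $C$ such that, for $n\ge n_0$, $0<t\le1$ and $g\in C_b^\infty$,
$$
\|\mathcal UQ_{t/n}^ng\|+\|Q_{t/n}^n\,\mathcal Ug\|\le C\big(t^{-w/2}\|g\|+t^N|g|_k\big). \tag{5}
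$$
The same bound holds with $P_t$ in place of $Q_{t/n}^n$.

It is essential that $N$ is arbitrary while $k$ stays fixed. Throughout this section, $\rho=\sqrt t$ and $L=w+2N$.

### 3.1 Noise derivatives and bracket derivatives

For $a=(\alpha,i)$ with $\|\alpha\|\le L$ and $1\le i\le d$, put
$$
U_a=\rho^{\|\alpha\|+1}\operatorname{ad}_\alpha V_i.
$$
These fields need not be linearly independent. Call a random vector field *negligible* if it and each of its $x$-derivatives are $O(\rho^{L+1})$ in every $L^q$, uniformly in $x$, $n$ and any time or step index.

For a vector field $U\in C_b^\infty$, the pull-back $X_s^*U=(\partial_xX_s)^{-1}U(X_s)$ satisfies
$$
d(X_s^*U)=\sum_i\rho^{\|i\|}X_s^*[V_i,U]\,dW_s^i.
$$
Iterating shows that its Taylor polynomial of degree $L$ at $\rho=0$ is $\sum_{\|\beta\|\le L}\rho^{\|\beta\|}S_s^\beta\operatorname{ad}_\beta U$. The remainder is negligible, by Taylor's integral formula and Lemma 5. Therefore
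$$
X_s^*U_{(\alpha,i)}=\sum_{\beta:\ \|\beta\alpha\|\le L}S_s^\beta\,U_{(\beta\alpha,i)}+\text{negligible}. \tag{6}
$$

From now on, $Z=(Z_l^j)\in\mathbb R^{nd}$ collects the Gaussian variables of all $n$ steps. Let $\mathcal G$ be the $\sigma$-field generated by all $(\omega_l^0,\phi_l,b_l)$. Put $F=g(X_1(x))$; vector fields act on $F$ in the variable $x$.

Variation of constants gives
$$
\partial_{Z_l^j}F=n^{-1/2}\sum_{i=1}^d\int_0^1\big(X^*_{(l-1+u)/n}\,\rho V_i\big)F\;\dot\phi_l^{ij}(u)\,du.
$$
Insert (6) with $\alpha$ empty. We obtain
$$
\partial_{Z_l^j}F=\sum_aA_{a,lj}\,U_aF+n^{-1/2}R_{lj}F, \tag{7}
$$
where the fields $R_{lj}$ are negligible and
$$
A_{(\alpha,i),lj}=n^{-1/2}\int_0^1S^\alpha_{(l-1+u)/n}\,\dot\phi_l^{ij}(u)\,du. \tag{8}
$$
The matrix $A$ has a fixed number of rows and $nd$ columns. It does not depend on the vector fields, on $x$ or on $\rho$. Put $\Delta=\Delta_n=\det(AA^\top)$.

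### 3.2 Nondegeneracy of $A$

**Lemma 7.** For every $q<\infty$ there is $n_0$ such that $\sup_{n\ge n_0}\mathbb E\Delta_n^{-q}<\infty$.

*Proof.* On paths starting at $0$ with a common Lipschitz bound, iterated integrals are Lipschitz functions of the path in the uniform norm. This follows by induction and integration by parts. We use it in Steps 1 and 2.

*Step 1. For each $r$ there is a smooth path $\gamma$, with $\gamma(0)=0$ and $\gamma^0(s)=s$, such that the functions $s\mapsto S_s^\alpha(\gamma)$, for words of length at most $r$, are linearly independent.*

For $r=0$ the only function is $1$. Suppose $\gamma$ works for $r$. Put $\gamma_M^0(s)=s$ and
$$
\dot\gamma_M^j(s)=\dot\gamma^j(s)+\sqrt2\cos(2\pi jMs),\qquad1\le j\le d.
$$
As $M\to\infty$, these paths converge uniformly to $\gamma$, with a common Lipschitz bound.

Take coefficients $c_{\alpha j}$, where $\alpha$ has length at most $r$ and $0\le j\le d$. Put $\Theta_j=\sum_\alpha c_{\alpha j}S^\alpha(\gamma)$. By the Riemann–Lebesgue lemma,
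$$
\int_0^1\Big|\frac d{ds}\sum_{\alpha,j}c_{\alpha j}S_s^{\alpha j}(\gamma_M)\Big|^2ds\longrightarrow\int_0^1\Big[\Big(\sum_{j=0}^d\Theta_j\dot\gamma^j\Big)^2+\sum_{j=1}^d\Theta_j^2\Big]ds.
$$
If the limit is zero, then $\Theta_1=\dots=\Theta_d=0$, hence $\Theta_0=0$, hence $c=0$. The limiting quadratic form is thus positive definite, and so is the form on the left for large $M$. For such $M$, the path $\gamma_M$ works for $r+1$.

*Step 2. There are $n_1,C,J$ such that $\mathbb P(\Delta_n\le\varepsilon)\le C\varepsilon^{1/J}$ for all $n\ge n_1$ and $\varepsilon>0$.*

Take $\gamma=(\gamma^0,\bar\gamma)$ from Step 1 with $r=L$. Define $v\in\mathbb R^{nd}$ by
$$
v_l=\sqrt n\,\big(\bar\gamma(l/n)-\bar\gamma((l-1)/n)\big).
$$
Then $|v|^2\to\int_0^1|\dot{\bar\gamma}|^2\in(0,\infty)$. Write $Z=\zeta v+Z^\perp$ with $Z^\perp\perp v$. The scalar Gaussian $\zeta$ is independent of $(Z^\perp,\mathcal G)$, and its density is bounded uniformly for large $n$.

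Let $\gamma^{(n)}$ be the path obtained from $W$ by setting $Z=v$ and $b_l=0$ for all $l$. It agrees with $\gamma$ at the grid points and has a deterministic Lipschitz bound independent of $n$. Let $\widetilde A$ be the matrix (8) computed from $\gamma^{(n)}$. Since $\phi_l(1)=I_d$,
$$
\widetilde A_{(\alpha,i),lj}=n^{-1/2}\big(S^\alpha_{l/n}(\gamma)\,\delta_{ij}+O(1/n)\big),
$$
with a deterministic error bound. So $\widetilde A\widetilde A^\top$ converges uniformly to the positive definite matrix with entries $\delta_{ij}\int_0^1S_s^\alpha(\gamma)S_s^\beta(\gamma)\,ds$. Hence $\det(\widetilde A\widetilde A^\top)\ge c>0$ for $n\ge n_1$.

Now fix $Z^\perp$ and condition on $\mathcal G$. Let $\nu(\alpha)$ count the nonzero letters of $\alpha$. Row $(\alpha,i)$ of $A$ is a polynomial in $\zeta$ of degree at most $\nu(\alpha)$. Its coefficient of $\zeta^{\nu(\alpha)}$ is the corresponding row of $\widetilde A$.

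Thus $\Delta_n$ is a polynomial in $\zeta$ of degree $J=2d\sum_{\|\alpha\|\le L}\nu(\alpha)$, with leading coefficient at least $c$. If $\Delta_n\le\varepsilon$, then $\zeta$ lies within $(\varepsilon/c)^{1/J}$ of one of the $J$ complex roots. This proves Step 2.

*Step 3. Amplification.*

Fix an integer $M$. Let $n\ge Mn_1$ and $n'=\lfloor n/M\rfloor$, and take $M$ disjoint blocks of $n'$ consecutive steps. In a block starting at time $\tau$, Chen's identity reads
$$
S_s^\alpha=\sum_{\alpha=\alpha'\alpha''}S_\tau^{\alpha'}S_{\tau,s}^{\alpha''},
$$
where $S_{\tau,s}$ denotes iterated integrals over $[\tau,s]$.

The columns of $A$ in block number $p$ therefore form a matrix $\Xi_p\,\Omega\,A^{(p)}$, where:

- $\Xi_p$ is triangular with unit diagonal when words are ordered by length;
- $\Omega$ is diagonal, with entries $(n'/n)^{(\|\alpha\|+1)/2}$;
- $A^{(1)},\dots,A^{(M)}$ are independent copies of the matrix (8) for $n'$ steps.

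The matrix $AA^\top$ dominates the contribution of each block, and $n'/n\ge1/(2M)$. Hence
$$
\Delta_n\ge c_M\max_{p\le M}\det\big(A^{(p)}A^{(p)\top}\big).
$$
Step 2 gives $\mathbb P(\Delta_n\le\varepsilon)\le C_M\varepsilon^{M/J}$. Choose $M>qJ$. ∎

### 3.3 Proof of Proposition 6

**Weights.** Let $\mathcal P$ be the class of scalar or $\mathbb R^{nd}$-valued random variables, indexed by $n$, with two properties:

- given $\mathcal G$, they are polynomials in $Z$ of degree bounded independently of $n$;
- their Euclidean norms are bounded in every $L^q$, uniformly in $n$.

By Lemma 5 and Minkowski's inequality, $\mathcal P$ contains each $S_1^\beta$ and each row of $A$. It is closed under sums, multiplication by scalar members, and inner products.

It is also closed under the gradient $\nabla_Z$ of scalars and the divergence $\delta u=Z\cdot u-\operatorname{div}_Zu$ of vectors. Indeed, polynomials of degree at most $r$ satisfy the dimension-free Gaussian inequalities
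$$
\mathbb E_Z|\nabla_Z\pi|^2\le r\,\mathbb E_Z|\pi|^2,\qquad
\mathbb E_Z|\delta u|^2\le(r+1)\,\mathbb E_Z|u|^2,\qquad
\|\pi\|_{L^q_Z}\le C_{q,r}\|\pi\|_{L^2_Z}.
$$
These follow from the Hermite expansion and hypercontractivity [Nu, Chapter 1]. The last one also holds for vector-valued $\pi$. We apply them conditionally on $\mathcal G$.

Call $G=\pi\Delta^{-r}$ a *weight* if $\pi\in\mathcal P$ is scalar and $r\ge0$ is an integer. Only finitely many weights will occur. By Lemma 7 we may choose $n_0$ so that they, and the powers of $\Delta^{-1}$ used below, are bounded in $L^2$ for $n\ge n_0$.

For a vector $u\in\mathcal P$, Gaussian integration by parts gives
$$
\mathbb E\big[\Delta^{-r}u\cdot\nabla_ZF\big]=\mathbb E\big[F\,\big(\Delta^{-r}\delta u+r\Delta^{-r-1}u\cdot\nabla_Z\Delta\big)\big]. \tag{9}
$$
To justify this, replace $\Delta$ by $\Delta+\eta$ and let $\eta\downarrow0$ by dominated convergence. The factor multiplying $F$ on the right is a weight.

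**Inverting (7).** Put $u_a=A^\top\operatorname{adj}(AA^\top)e_a$, where $\operatorname{adj}$ is the adjugate and $e_a$ is a coordinate vector. Then $u_a\in\mathcal P$ and $Au_a=\Delta e_a$. Taking the inner product of (7) with $u_a$ gives
$$
\Delta\,U_aF=u_a\cdot\nabla_ZF+R_aF,\qquad R_a=-n^{-1/2}\sum_{l,j}u_{a,lj}R_{lj}. \tag{10}
$$
The field $R_a$ is negligible. Indeed, $|R_a|\le|u_a|\,(n^{-1}\sum_{l,j}|R_{lj}|^2)^{1/2}$, and the same holds for its $x$-derivatives.

**Removing one derivative.** For a weight $G$, put $T_Gg(x)=\mathbb E[G\,g(X_1(x))]$. Then $\|T_Gg\|\le C\|g\|$. Since $G$ does not depend on $x$, (9) and (10) give
$$
U_aT_G=T_{G'}+\mathcal R. \tag{11}
$$
Here $G'$ is a weight, and $\mathcal Rg$ is a finite sum of terms $\mathbb E[\widetilde G\,RF]$ with $\widetilde G$ a weight and $R$ negligible. By Lemma 5 and Hölder's inequality, every such operator satisfies
$$
\|\nabla^j\mathcal Rg\|\le C\rho^{L+1}|g|_{j+1},\qquad j\ge0. \tag{12}
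$$
Next, $(U_ag)(X_1)=(X_1^*U_a)F$. Applying (6) and then (11) gives
$$
T_GU_a=T_{G''}+\mathcal R', \tag{13}
$$
where $G''$ is a weight and $\mathcal R'$ satisfies (12).

**Conclusion.** Write $\rho^w\mathcal U=U_{a_1}\cdots U_{a_k}$, and note that $T_1=Q^n_{t/n}$. Applying (11) or (13) $k$ times yields
$$
\rho^w\mathcal UT_1=T_G+\sum_{j=1}^kU_{a_1}\cdots U_{a_{j-1}}\mathcal R_j,\qquad
\rho^wT_1\mathcal U=T_{G'}+\sum_{j=1}^k\mathcal R_j'\,U_{a_{j+1}}\cdots U_{a_k}.
$$
By (12), each right side applied to $g$ is bounded by $C\|g\|+C\rho^{L+1}|g|_k$. Dividing by $\rho^w$ proves (5).

For $P_t$, take the Wong–Zakai scheme. By (2), (3) and telescoping, $Q_{t/n}^ng\to P_tg$ for every $g\in C_b^\infty$. By (3) and the Arzelà–Ascoli theorem, all derivatives converge locally uniformly. So (5) passes to the limit. ∎

## 4. Proof of Theorem 1

Fix a smooth, compactly supported probability density $\kappa$ on $\mathbb R^D$. For a bounded $\theta$-Hölder $f$, put
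$$
f_r=f*\big(r^{-D}\kappa(\cdot/r)\big),\qquad g_r=r\,\partial_rf_r.
$$
For $0<r\le1$ we have $[f_r]_\theta\le[f]_\theta$ and
$$
\|f-f_r\|+\|g_r\|\le Cr^\theta[f]_\theta,\qquad|f_r|_k+|g_r|_k\le Cr^{\theta-k}[f]_\theta. \tag{14}
$$

**Lemma 8.** Let $1\le k\le w$, $N\ge kw/\theta$, $0<t\le1$ and $\eta\ge0$. Suppose a linear map $T:C_b^\infty\to C_b$ satisfies $\|Tg\|\le C_0|g|_k$ and
$$
\|Tg\|\le C_0\big(s^{-w/2}\|g\|+(s^N+\eta)|g|_k\big)\qquad\text{for all }0<s\le t. \tag{15}
$$
Then, for $0<\varepsilon\le\sqrt t$,
$$
\|Tf_\varepsilon\|\le CC_0[f]_\theta\big(t^{(\theta-w)/2}+\eta\,\varepsilon^{-k}\big).
$$
If $\eta=0$, then $Tf_\varepsilon$ converges uniformly as $\varepsilon\downarrow0$.

*Proof.* Normalize $C_0=[f]_\theta=1$ and write
$$
Tf_\varepsilon=Tf_{\sqrt t}-\int_\varepsilon^{\sqrt t}Tg_r\,\frac{dr}r.
$$
The first term is at most $Ct^{(\theta-k)/2}\le Ct^{(\theta-w)/2}$.

For $r=u\sqrt t$ with $0<u\le1$, use (15) with $s=t\,u^{\theta/w}$. Then
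$$
s^{-w/2}r^\theta=t^{(\theta-w)/2}u^{\theta/2},\qquad
s^Nr^{\theta-k}\le t^{(\theta-k)/2}u^{N\theta/w+\theta-k}\le t^{(\theta-w)/2}u^\theta.
$$
By (14),
$$
\|Tg_r\|\le Ct^{(\theta-w)/2}u^{\theta/2}+C\eta\, r^{-k}.
$$
Integrating against $dr/r$ proves both assertions. ∎

*Proof of Theorem 1.* Let $T=\mathcal UP_t\,\mathcal U'$, let $k$ be its total order, and choose an integer $N\ge kw/\theta$. By (3), $\|Tg\|\le C|g|_k$. For $0<s\le t$, write
$$
T=(\mathcal UP_{s/2})\,P_{t-s}\,(P_{s/2}\,\mathcal U').
$$
Apply Proposition 6, with $N+w$ in place of $N$, first to the left factor and then to the right factor. Skip a factor if its monomial is empty. Together with (3), this gives (15) with $\eta=0$.

Lemma 8 now bounds $\lim_{\varepsilon\downarrow0}Tf_\varepsilon$. For $f\in C_b^\infty$, the limit is $Tf$. For bounded Hölder $f$ and empty $\mathcal U'$, we have $P_tf_\varepsilon\to P_tf$ uniformly, so the limit is the distribution $\mathcal UP_tf$. ∎

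## 5. The error of one step

Theorem 1 does not control derivatives along $V_0$. We remove them from the local error by conjugating with the flow of $V_0$.

**Lemma 9.** Fix a scheme of degree $m$ and an integer $N\ge1$. There are finitely many monomials $\mathcal U_\iota$, of weights $w_\iota\ge m+1$, such that for $0<h\le1$, as operators on $C_b^\infty$,
$$
Q_h-P_h=\sum_\iota h^{w_\iota/2}\,\mathcal U_\iota K_\iota+h^NR, \tag{16}
$$
$$
Q_h-P_h=\sum_\iota h^{w_\iota/2}K'_\iota\,\mathcal U_\iota+h^NR'. \tag{17}
$$
The operators $K_\iota,K'_\iota,R,R'$ depend on $h$ and preserve $C_b^\infty$. Uniformly in $h$,
$$
[K_\iota g]_\theta\le C[g]_\theta,\qquad\|K_\iota'g\|\le C\|g\|,\qquad\|Rg\|+\|R'g\|\le C|g|_{2m+2}.
$$

*Proof.* For $s\in\mathbb R$, let $\Gamma_sg=g\circ e^{sV_0}$, and define the vector field $V_i(s)=\Gamma_sV_i\Gamma_{-s}$. Taylor's formula gives
$$
V_i(s)=\sum_{j<N}\frac{s^j}{j!}(\operatorname{ad}V_0)^jV_i+s^N\widehat V_i(s). \tag{18}
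$$
Each $C_b^r$ norm of the vector field $\widehat V_i(s)$ is at most $Ce^{C|s|}$.

Let $\Phi_{r,s}$ be composition with the flow of (1) from time $r$ to time $s$. For the scheme, put
$$
\Psi_{r,s}=\Gamma_{h\omega^0(r)}\Phi_{r,s}\Gamma_{-h\omega^0(s)},\qquad H_s=\sqrt h\sum_{i\ge1}\dot\omega^i_s\,V_i(h\omega^0(s)).
$$
For the diffusion, put instead
$$
\Psi_{r,s}=\Gamma_{hr}P_{h(s-r)}\Gamma_{-hs},\qquad H_s=\frac h2\sum_{i\ge1}V_i(hs)^2.
$$
The operator $\mathbb E[\Psi_{0,1}]\Gamma_h$ equals $Q_h$ in the first case and $P_h$ in the second. In both cases,
$$
\partial_r\Psi_{r,s}=-H_r\Psi_{r,s},\qquad\partial_s\Psi_{r,s}=\Psi_{r,s}H_s.
$$
Iterating the first equation gives
$$
\Psi_{0,1}=\sum_{k=0}^m\int H_{s_1}\cdots H_{s_k}\,ds+\int H_{s_1}\cdots H_{s_{m+1}}\Psi_{s_{m+1},1}\,ds, \tag{19}
$$
where the integrals are over increasing times in $[0,1]$.

Insert (18), multiply on the right by $\Gamma_h$, and take expectations. All random coefficients and derivatives of ODE flows are bounded by $Ce^{C\operatorname{Lip}\omega}$, which is integrable. For the diffusion we use (3).

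Each term has at most $2m+2$ vector-field factors. So the terms containing some $\widehat V_i$ contribute $h^NR$, with $R$ as stated.

Every other term has the form $h^{w/2}\mathcal UK$, where $\mathcal U$ is a monomial of weight $w$ and $K$ is a weighted average of operators $\Gamma_h$ or $\Psi_{s,1}\Gamma_h$. Such a $K$ satisfies the Hölder bound.

Terms of weight $w\le m$ arise only from the first sum in (19). Their total contribution to $Q_h-P_h$ is
$$
\sum_{w\le m}h^{w/2}\mathcal D_w\Gamma_h,
$$
with differential operators $\mathcal D_w$ independent of $h$. Apply $Q_h-P_h$ to $\Gamma_{-h}g$ and use (2). We may assume $N\ge m+1$, so all remaining terms are $O(h^{(m+1)/2})$. Hence $\sum_{w\le m}h^{w/2}\mathcal D_wg=O(h^{(m+1)/2})$ as $h\downarrow0$, for every $g\in C_b^\infty$. Every $\mathcal D_w$ therefore vanishes, which proves (16).

For (17), iterate the second differential equation. This gives (19) with last integrand $\Psi_{0,s_1}H_{s_1}\cdots H_{s_{m+1}}$. Then write
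$$
\Psi_{0,1}\Gamma_h=\Gamma_h\,(\Gamma_{-h}\Psi_{0,1}\Gamma_h).
$$
The conjugation replaces each $V_i(s)$ by $V_i(s-h)$. Expand these fields by (18). All flow and semigroup operators now stand to the left of the derivatives, and they are contractions in the supremum norm. The terms of weight at most $m$ sum to $\Gamma_h\sum_{w\le m}h^{w/2}\mathcal D_w'$ and vanish by (2), as before. ∎

## 6. Proofs of Theorems 2 and 3

Truncating the values of $f$ does not increase $[f]_\theta$. By dominated convergence we may therefore assume that $f$ is bounded. Normalize $[f]_\theta=1$.

For a step size $h$, put $\varepsilon=h^{(m+1)/(2\theta)}$. Fix $N\ge(m+1)/2+(m+1)^2/\theta$ in Lemma 9. By (14),
$$
\|f-f_\varepsilon\|+h^N|f_\varepsilon|_{2m+2}\le Ch^{(m+1)/2}. \tag{20}
$$

### Proof of Theorem 2

We claim that for all $h,t\in(0,1]$,
$$
\|(Q_h-P_h)P_tf\|\le Ch^{(m+1)/2}\,t^{(\theta-m-1)/2}. \tag{21}
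$$
For $t\le h$, this follows from (3) and (4). For $h<t$, replace $f$ by $f_\varepsilon$ and use (17), (3), (20) and Theorem 1. The left side is then at most
$$
Ch^{(m+1)/2}+Ct^{\theta/2}\sum_\iota(h/t)^{w_\iota/2}.
$$
Since $w_\iota\ge m+1$, the claim follows.

Now telescope:
$$
Q_{h_1}\cdots Q_{h_n}-P_1=\sum_{l=1}^nQ_{h_1}\cdots Q_{h_{l-1}}(Q_{h_l}-P_{h_l})P_{1-t_l}.
$$
Each $Q_h$ is a contraction in the supremum norm. Use (21) for $l<n$ and (4) for $l=n$. This proves the first assertion.

On the graded mesh, put $j=n-l$. For $j\ge1$ we have $1-t_l=(j/n)^\mu$ and $h_l/(1-t_l)\le C/j$. The bound becomes
$$
Cn^{-\mu\theta/2}\Big(1+\sum_{j=1}^{n-1}j^{(\mu\theta-m-1)/2}\Big)\le Cn^{-(m-1)/2},
$$
because $\mu\theta>m-1$. ∎

### Proof of Theorem 3

Let $h=1/n$. By (4) we may assume that $n$ is large. By (20) it suffices to treat $f_\varepsilon$. We have
$$
(Q_h^n-P_1)f_\varepsilon=\sum_{j=0}^{n-1}P_{(n-1-j)h}(Q_h-P_h)Q_h^jf_\varepsilon.
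$$
We show that every summand is $O(h^{(m+1)/2})$. The remainders $h^NR$ and $h^NR'$ of Lemma 9 contribute at most this amount, by (3) and (20).

*Case $j<n/2$.* Here $t=(n-1-j)h\ge1/4$. Use (16). By Theorem 1 and (3),
$$
\|P_t\,\mathcal U_\iota K_\iota Q_h^jf_\varepsilon\|\le C[K_\iota Q_h^jf_\varepsilon]_\theta\le C.
$$

*Case $j\ge n/2$.* Use (17). It suffices to show that $\|\mathcal UQ_h^jf_\varepsilon\|\le C$ for each monomial $\mathcal U$ in the finite list.

Let $\mathcal U$ have order $k$ and weight $w\ge m+1$. Choose an integer $N'\ge kw/\theta$, take $n_0$ from Proposition 6 for $\mathcal U$ and $N'$, and assume $n\ge2n_0$.

For $0<s\le1/2$, put $l=\max(n_0,\lceil s/h\rceil)$. Then $l\le j$ and $s\le lh\le s+n_0h$. Apply Proposition 6, with $l$ steps and total time $lh$, to $Q_h^{j-l}g$. With (3), this gives
$$
\|\mathcal UQ_h^jg\|\le C\big(s^{-w/2}\|g\|+(s^{N'}+h^{N'})|g|_k\big).
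$$
Also $\|\mathcal UQ_h^jg\|\le C|g|_k$ by (3). Lemma 8, with $t=1/2$ and $\eta=h^{N'}$, yields
$$
\|\mathcal UQ_h^jf_\varepsilon\|\le C\big(1+h^{N'-k(m+1)/(2\theta)}\big)\le C.
$$
Summing the $n$ terms proves the theorem. ∎

Because $\theta$ is arbitrary, Theorem 3 also reaches discontinuous payoffs.

**Corollary 10.** Fix a Gaussian scheme of degree $m$, a point $x$ and a Borel set $\mathcal A$. Suppose that
$$
\mathbb P_x\big(\operatorname{dist}(\xi_1,\partial\mathcal A)\le r\big)\le Cr^a
$$
for some $a>0$ and all $r\in(0,1]$. Then, for every $\eta>0$,
$$
|P_1\mathbf 1_{\mathcal A}(x)-Q_{1/n}^n\mathbf 1_{\mathcal A}(x)|\le C_\eta\, n^{-(m-1)/2+\eta}.
$$

*Proof.* Put $f^-=\min(1,\operatorname{dist}(\cdot,\mathcal A^c)/r)$ and $f^+=(1-\operatorname{dist}(\cdot,\mathcal A)/r)_+$. Then $f^-\le\mathbf 1_{\mathcal A}\le f^+$ and $[f^\pm]_\theta\le r^{-\theta}$. The two functions differ only within distance $r$ of $\partial\mathcal A$. By Theorem 3, the error is at most $C(r^a+r^{-\theta}n^{-(m-1)/2})$. Take $r=n^{-(m-1)/(2a)}$ and $\theta$ small. ∎

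## 7. Proof of Theorem 4

By the hypothesis with $\theta=j^{-2}$, for each $j\ge3$ we can choose $0<r_j\le2^{-j}$ such that $\varpi(r_j^j)\ge r_j^{1/j}$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$
\sigma(x)=\sum_{j\ge3}r_j^{j-2}\chi(x/r_j),\qquad V_0=0,\quad V_1=\partial_x,\quad V_2=\sigma(x)\,\partial_y.
$$
Since $\sum_jr_j^{j-2-k}<\infty$ for every $k$, we have $\sigma\in C_b^\infty$.

Fix a large $j$. Put $r=r_j$, $\lambda=r^{-j}$ and $f(x,y)=\cos\lambda y$. Concavity gives $\varpi(s)\ge\varpi(1/\lambda)\min(1,\lambda s)$, so
$$
\|f\|_\varpi\le3r^{-1/j}. \tag{22}
$$
Conditioning on $B^1$ gives
$$
u(x):=P_1f(x,0)=\mathbb E\exp\Big(-\frac{\lambda^2}2\int_0^1\sigma(x+B_s^1)^2\,ds\Big).
$$
Here $\sigma=0$ on $(-\infty,0]$, and $\lambda\sigma\ge r^{-2}$ on $[r,\infty)$.

Let $\tau$ be the time at which $B^1$ first hits $-r$. For $x\ge2r$,
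$$
0\le u(x)\le\mathbb E\exp\big(-\tfrac12r^{-4}\min(\tau,\tfrac12)\big)\le e^{-1/r}+e^{-1/(4r^4)}=o(r).
$$
This estimate uses only half of the time interval. The strong Markov property and the reflection principle therefore give, for large $j$,
$$
u(0)\le\mathbb P\big(\max_{[0,1/2]}B^1<2r\big)+o(r)\le3r.
$$
On the other hand,
$$
u(-r)\ge\mathbb P\big(\max_{[0,1]}B^1\le r\big)\ge r/2.
$$

*Part 1.* We have $u(-r)-2u(2r)+u(5r)\ge r/2-o(r)$, so $\|u''\|\ge c/r$. By (22),
$$
\frac{\|V_1^2P_1f\|}{\|f\|_\varpi}\ge c\,r^{-1+1/j}\longrightarrow\infty\qquad(j\to\infty).
$$

*Part 2.* Start either scheme at the origin. Condition on the increments of the $x$-coordinate and, for Ninomiya–Victoir, on the coins. The final $y$-coordinate is then a centred Gaussian, so the conditional mean of $f$ is nonnegative.

That mean equals $1$ if the $x$-coordinate is nonpositive at all $n$ grid times. By Sparre Andersen's theorem for symmetric continuous random walks, this event has probability $\binom{2n}n4^{-n}\ge1/(2\sqrt n)$.

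Take $n=\lfloor(8r)^{-2}\rfloor$. Then $Q_{1/n}^nf(0,0)\ge4r$, whereas $P_1f(0,0)\le3r$. By (22),
$$
\frac{\|P_1f-Q_{1/n}^nf\|}{\|f\|_\varpi}\ge\frac13r^{1+1/j}\ge c\,n^{-1/2-1/(2j)}.
$$
Letting $j\to\infty$ rules out every $p>1/2$. ∎

Part 1 also shows that these vector fields violate UFG. Theorems 1–3 nevertheless apply to them.
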